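# On elliptic islands of soft Sinai billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the smooth flows obtained from a dispersing billiard on the two-torus when its walls are replaced by a steep repelling potential $W(Q/\varepsilon)$. The table is arbitrary. The barrier $W$ may be a power, an exponential, a Gaussian, a Fermi function or a standard smooth barrier of finite range. We prove that elliptic islands exist for an open and dense set of small $\varepsilon$, and that infinitely many coexist for a residual set. For these barriers this proves a conjecture of Turaev and Rom-Kedar, with no genericity assumption. We also obtain ballistic islands, so the soft periodic Lorentz gas is not diffusive for an open and dense set of small $\varepsilon$.

## 1. Introduction

Sinai [S] proved that the billiard in the complement of finitely many strictly convex scatterers on the torus is ergodic. When the horizon is finite, the associated periodic Lorentz gas is diffusive [BS]. Hard walls are an idealization of steep smooth potentials, and it is an old question whether these properties survive the smoothing. Ergodicity does survive for certain special circularly symmetric potentials [DL].

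The smooth flow converges to the billiard flow, with all derivatives, near orbits that meet the walls transversally [TR, RRT]. Near a grazing orbit it does not: the smooth flow folds unstable curves. Turaev and Rom-Kedar [TR, RT] showed that this fold produces elliptic islands close to a table that has a periodic or homoclinic orbit tangent to the boundary. Donnay [Do1, Do2] used the same mechanism for circular scatterers and short-range potentials, and islands also arise from special orbits through corners [TR2]. These results start from a special orbit, which is obtained by choosing or adjusting the geometry. The phenomenon is expected to be general; we give the conjecture as it is recalled in [K].

**Conjecture** (Turaev and Rom-Kedar). *For sufficiently steep smooth approximations of a dispersing billiard, the parameters with elliptic islands are dense.*

The route proposed in [TR] is to prove that tables with a tangent periodic orbit are dense, and Osterman [O] obtained a partial result in this direction. That statement would still require perturbing the table. To our knowledge it was not known whether a given table, with a given barrier, has islands even along one sequence $\varepsilon\to0$. Ballistic islands have been found numerically in the soft Lorentz gas [K].

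We prove the conjecture with the table and the barrier fixed, so that only the steepness varies. For every table, every small $\varepsilon$ is approximated by parameters with a generically unfolding homoclinic tangency. The flow is therefore non-ergodic for an open and dense set of small $\varepsilon$. This is the analogue for soft billiards of Duarte's theorem [Du] on the standard map.

The plan of the proof comes from De Simoi's work on the standard map [DS]. He considers orbits that cross the critical region once, and refines their past and their future together, at matched expansion rates. He shows that the resulting tangency parameters cover the parameter interval at every generation. He then controls the motion of the fold relative to the hyperbolic structure. Related ideas are Newhouse's persistent tangencies [N] and the recurrent compact sets of Moreira and Yoccoz [MY].

Both steps need a new argument here. A billiard has no explicit Markov structure with small gaps, so we deduce the covering from the growth lemma by averaging over scales. Moreover, the fold need not move faster than the invariant curves, and for barriers of finite range we cannot exclude that their relative speed vanishes. We show instead that the splitting is a strictly concave function of $\varepsilon$.

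We assume a regularity condition on the tail of the barrier. We make no claim about the measure of the set of parameters with islands beyond its positivity in every interval.

Section 2 states the Main Theorem and the results that we quote. Section 3 constructs the covering and follows the invariant curves as the parameter changes. Section 4 proves the Main Theorem, in several stages. The appendix contains the proofs of two technical lemmata.

## 2. Definitions and statement of results

A *dispersing table* $\mathcal D$ is the complement, in a flat torus $\mathbb T^2$, of finitely many disjoint convex scatterers with $C^\infty$ boundaries of positive curvature. The horizon may be finite or infinite. A *pattern function* is a function $Q\in C^\infty(\mathbb T^2)$ that is positive inside $\mathcal D$, negative inside the scatterers, and has $dQ\ne0$ on $\partial\mathcal D$.

**Definition 2.1.** A *barrier* is a $C^\infty$ function $W\ge0$ on an interval $(t_-,\infty)$, $t_-\ge-\infty$, with $\sup W>1/2$ and with $W'<0$ wherever $W>0$. Put $t_\infty=\sup\{t:W(t)>0\}\le\infty$ and $\ell=-W/W'$. The barrier is *admissible* if, as $t\uparrow t_\infty$,
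$$\ell'(t)\to\gamma\in[0,\infty),\qquad \ell^{\,j-1}\ell^{(j)}=O(1)\quad\text{for each }j\ge2 .$$

This is a smooth form of the von Mises condition of extreme value theory. It holds with $\gamma=1/\alpha$ for $t^{-\alpha}$, $\alpha>0$. It holds with $\gamma=0$ for $e^{-t}$, $e^{-t}/t$, $e^{-t^2}$ and $(1+e^t)^{-1}$, and for the finite range barrier that equals $e^{1/t}$ for $t<0$ and vanishes for $t\ge0$.

The *soft billiard* is the flow of
$$H_\varepsilon(q,p)=\tfrac12|p|^2+W\big(Q(q)/\varepsilon\big)\quad\text{on the level }H_\varepsilon=\tfrac12 .$$
A billiard orbit is *regular* if it is nowhere tangent to $\partial\mathcal D$. Regular periodic orbits exist: a shortest segment between two scatterers carries one. Such an orbit $P$ is hyperbolic and has a continuation $P_\varepsilon$ for small $\varepsilon$.

An elliptic periodic orbit is *generic* if it has no resonance of order at most four and its first Birkhoff coefficient is nonzero. This is an open condition. By Moser's twist theorem such an orbit is the center of thin invariant solid tori, which we call *elliptic islands*. An island is *ballistic* if its center has nonzero homology class in $\mathbb T^2$.

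**Main Theorem.** *Let $\mathcal D$ be a dispersing table, $Q$ a pattern function, $W$ an admissible barrier and $P$ a regular periodic orbit. There exists $\varepsilon_0>0$ such that:*

*(a) for a dense set of $\varepsilon\in(0,\varepsilon_0)$, the orbit $P_\varepsilon$ has a quadratic homoclinic tangency that unfolds generically with $\varepsilon$;*

*(b) for an open and dense set of $\varepsilon\in(0,\varepsilon_0)$, the soft billiard has an elliptic island and is not ergodic; for a residual set it has infinitely many elliptic islands, whose centers accumulate on $P_\varepsilon$;*

*(c) for an open and dense set of $\varepsilon\in(0,\varepsilon_0)$, it has a ballistic island. The mean square displacement of the lifted flow on the plane then grows like $t^2$.*

For $W(t)=t^{-\alpha}$, rescaling the momenta turns $\varepsilon$ into the energy $E=\frac12\varepsilon^{-\alpha}$. This gives a statement about a single Hamiltonian.

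**Corollary 2.2.** *For every dispersing table, pattern function and $\alpha>0$, the flow of $\frac12|p|^2+Q^{-\alpha}$ is non-ergodic for an open and dense set of sufficiently high energies.*

We now recall the facts about billiards that we use. Let $M=\partial\mathcal D\times[-\pi/2,\pi/2]$, with coordinates $(r,\varphi)$. Let $T$ be the collision map, $\tau$ the free flight, and $\mu$ the invariant probability proportional to $\cos\varphi\,dr\,d\varphi$. The involution $\iota(r,\varphi)=(r,-\varphi)$ conjugates $T$ to $T^{-1}$. We count tangencies as collisions, and let $M_{\rm reg}$ be the open set of points $x$ such that neither $x$ nor $Tx$ is tangential. With $\mathcal K$ the curvature of the boundary, put
$$\mathcal C^u=\{\mathcal K_{\min}\le d\varphi/dr\le\mathcal K_{\max}+1/\tau_{\min}\},\qquad \mathcal C^s=\iota\,\mathcal C^u .$$
On $M_{\rm reg}$ the derivative $DT$ maps $\mathcal C^u$ into its interior. Curves tangent to $\mathcal C^u$ have length at most some $L_0$.

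The *homogeneity strips* are the sets $(k+1)^{-2}<\pi/2-|\varphi|<k^{-2}$, $k\ge k_0$, together with one central strip. A curve is *$n$-homogeneous* if, for each $0\le j\le n$, the map $T^j$ is smooth on it and sends it into a single strip. An *unstable curve* is a smooth $0$-homogeneous curve tangent to $\mathcal C^u$, of curvature at most $B$. The constant $B$ may be fixed as large as we wish.

Let $\Gamma$ be an unstable curve and $m_\Gamma$ its normalized length. For $x\in\Gamma$, take the maximal $n$-homogeneous subcurve containing $x$. Let $d_n(x)$ be the distance, along its $T^n$-image, from $T^nx$ to the nearer end. The following are the standard expansion, curvature, distortion, growth and equidistribution estimates [CM, Chapters 4, 5, 7], [C].

- **(F1)** There is $\Lambda>1$ with $|DT^nv|\ge C^{-1}\Lambda^n|v|$ for $v\in\mathcal C^u$. Also $\|DT(x)\|\le C\tau(x)/\cos\varphi(Tx)$ and $\tau(x)\le C\cos^{-2}\varphi(Tx)$.
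- **(F2)** There is $n_0$ such that the components of $T^n\Gamma$ have curvature at most $B/2$ for $n\ge n_0$.
- **(F3)** If $\Gamma$ is $n$-homogeneous, the logarithm of the expansion of $T^n$ along $\Gamma$ is $\frac13$-Hölder with respect to length on $T^n\Gamma$, with a uniform constant $C_d$.
- **(F4)** There is $\vartheta<1$ with $m_\Gamma\{d_n<\eta\}\le C(1+\vartheta^n/|\Gamma|)\,\eta$ for all $n\ge0$ and $\eta>0$.
- **(F5)** For continuous $f$, we have $\int f\circ T^n\,dm_\Gamma\to\int f\,d\mu$, uniformly over unstable curves of length bounded below.

The width of the strips gives $d_n(x)\le C\cos^{3/2}\varphi(T^nx)$. Hence (F1) yields
$$\|DT(T^{n-1}x)\|\le C\,d_n(x)^{-2}. \tag{2.1}$$

We also quote the birth of islands from a tangency [MR, GG], [DGG, Theorem 1].

**Theorem 2.3.** *Consider a $C^\infty$ one-parameter family of symplectic surface maps, defined near a saddle and near one of its homoclinic orbits. Suppose that at $\varepsilon_1$ this orbit is a quadratic tangency that splits with nonzero speed. Then there are open parameter intervals $J_k$, for all large $k$, converging to $\varepsilon_1$, with the following property. For $\varepsilon\in J_k$ there is a generic elliptic periodic orbit that makes $k$ iterations near the saddle and follows the homoclinic excursion once.*

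We close the section with the scales attached to the barrier. Write $D=\varepsilon\partial_\varepsilon$, and fix
$$\chi=\frac{2}{2+3\gamma},\qquad \chi<a<\min(2,1/\gamma),\quad a\ne1,\qquad a'=\min(a,1)\ge\chi .$$
Throughout, $o(1)$ refers to $\varepsilon\to0$ and is uniform in all other data. The next lemma is proved in Appendix A.1.

**Lemma 2.4.** *(a) For each $j\ge0$, we have $t^jW^{(j)}(t)=O(t^{-a})$ as $t\to\infty$.*

*(b) For small $\varepsilon$, the equation $W(t_*)=(\varepsilon\ell(t_*))^{3/2}$ has a unique solution near $t_\infty$. Put $h=\varepsilon\ell(t_*)$ and $\beta_*=\varepsilon t_*$. Then*
$$Dh/h\to\chi,\qquad (D\beta_*-\beta_*)/h\to-\tfrac32\chi,$$
*and all $D$-derivatives of these two ratios tend to zero. Moreover $h=\varepsilon^{\chi+o(1)}$ and $|D^j\beta_*|\le\varepsilon^{\chi-o(1)}$ for each $j\geq0$.*

*(c) On $I_\gamma=\{z:1+\gamma z>0\}$, the functions $w_\varepsilon(z)=W(t_*+\ell(t_*)z)/W(t_*)$ converge locally uniformly to $w_0(z)=(1+\gamma z)^{-1/\gamma}$, read as $e^{-z}$ if $\gamma=0$. For each $z_0\in I_\gamma$ and $j,k\geq0$,*
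$$|D^j\partial_z^kw_\varepsilon(z)|\le C(1+|z|)^{-k-a}\qquad(z\ge z_0).$$

The fold will be found in a layer of width $h$ around the level $Q=\beta_*$.

## 3. Covering of the grazing directions

### 3.1. Grazing lines

Choose a line tangent to a scatterer that continues, in both directions, to a transversal collision in the interior of a homogeneity strip. Such a line exists: only countably many tangent lines have rational direction or are tangent to a second scatterer, and the collision angles vary strictly monotonically with the line.

Take Cartesian coordinates $(q_1,q_2)$ in which this line is $q_2=0$, the tangency is at the origin, and the scatterer lies below. Along a nearby line $q_2=\theta q_1+b$, the function $Q$ has a nondegenerate minimum $\beta$, attained at some $q_1=q_1^*$. We have
$$d\beta=\partial_{q_2}Q\cdot(db+q_1^*\,d\theta),\qquad \partial_{q_2}Q>0, \tag{3.1}$$
with $\partial_{q_2}Q$ evaluated at the minimum. So $(\theta,\beta)$ are coordinates on these lines, and the tangent lines are those with $\beta=0$.

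By the Morse lemma, $Q=\beta+u^2$ along the line, where $u(q_1,\theta,\beta)$ is smooth and $\partial_{q_1}u>0$. Thus $(u,\theta,\beta)$ are local coordinates for a position and a direction. Fix a small $u_0>0$ and define the sections $\Sigma^\pm=\{u=\pm u_0\}$.

Let $\Psi_0^+:\Sigma^+\to M$ be the passage to the next collision. Let $\Psi^-_0:\Sigma^-\to M$ be the same map for the reversed velocity. The curves $\theta\mapsto\Psi_0^\pm(\theta,0)$ come from pencils focused at the tangency point, so they are tangent to the interior of $\mathcal C^u$. We take $B$ larger than twice their curvature near $\theta=0$, and twice that of the local invariant manifolds of $P$.

### 3.2. Arcs and their refinement

**Lemma 3.1.** *For each $\eta>0$ there is a compact subset of $M_{\rm reg}$ that contains every point $x$ lying on a $1$-homogeneous curve tangent to $\mathcal C^u$, at distance at least $\eta$ from its ends.*

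*Proof.* The width of the strips bounds $\cos\varphi(x)$ from below. By (F1), the image curve extends at least $\eta/C$ on both sides of $Tx$. This bounds $\cos\varphi(Tx)$ from below, and hence $\tau(x)$ from above. The rays issuing from the curve form a divergent pencil, whose width on each side of the ray of $x$ is bounded below. They all reach the same scatterer without meeting another. So the distance from the ray of $x$ to the other scatterers is bounded below. These bounds define a compact subset of $M_{\rm reg}$. ∎

Put $C_H=C_d\big(L_0\exp(C_dL_0^{1/3}+2)\big)^{1/3}+2$. A *$\delta$-arc* is a smooth parametrization $\zeta:[-1,1]\to M$ of an unstable curve such that
$$|\zeta'(0)|\ge\delta,\qquad \big|\log|\zeta'(s)|-\log|\zeta'(s')|\big|\le C_H|s-s'|^{1/3}.$$
By (F3) there is $C_*$, independent of $\delta$ and $n$, such that $|(T^n\zeta)'|$ varies by a factor at most $C_*$ on any interval whose image under $\zeta$ is $n$-homogeneous.

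Given $L$ and $N$, consider pairs $(x,\lambda)\in[-\frac12,\frac12]\times[L,2L]$ and write $\rho=e^{-\lambda}$. The pair is *good for $\zeta$, with time $n\in[n_0,N]$*, if $\zeta([x-3\rho,x+3\rho])$ is $n$-homogeneous and $\rho|(T^n\zeta)'|\ge2\delta$ on this interval.

**Lemma 3.2.** *For every sufficiently small $\delta$ and every $L$ sufficiently large in terms of $\delta$, there is $N$ such that, for every $\delta$-arc, the good pairs have more than half of the total measure.*

*Proof.* Constants denoted by $C$ do not depend on $\delta$ or $L$. Write $J_n(x)=|(T^n\zeta)'(x)|$ and $d_n=d_n(\zeta(x))$. Given $(x,\lambda)$, let $n$ be the first integer with $\rho J_n(x)\ge2C_*\delta$. If $L$ is large then $n\ge1$, and (F1) gives $n\le N$ with $N\leq CL$. By minimality and (2.1),
$$2C_*\delta\le\rho J_n(x)\le C\delta\,d_n^{-2}.$$
If $n\ge n_0$ and $d_n>3C_*\rho J_n(x)$, the pair is good.

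Fix $x$ and $n$. The values of $\lambda$ that have first time $n$ and are not good thus form a set of measure at most $\log^+(C\delta d_n^{-3})$ if $n\ge n_0$. For $n<n_0$ the measure is at most $\log^+(Cd_n^{-2})$. By (F4),
$$\int\log^+(C\delta d_n^{-3})\,dx=\int_0^\infty\operatorname{Leb}\{d_n<(C\delta e^{-v})^{1/3}\}\,dv\le C(1+\vartheta^n/\delta)\,\delta^{1/3}.$$
In the same way, the terms with $n<n_0$ are bounded in terms of $\delta$ alone. Summing over $n\le N$, the pairs that are not good have measure at most $C\delta^{1/3}L+C_\delta$. This is less than $L/2$ if $\delta$ is small and $L$ is then large. ∎

We always take $e^{-L}\le C_H^{-3}$. The refinement persists under perturbation.

**Lemma 3.3.** *Given $\delta$, $L$ and $N$, there are a compact set $\mathcal R\subset M_{\rm reg}$ and $\nu>0$ with the following property. Let $F$ be $\nu$-close to $T$ in $C^2(\mathcal R)$. Let $(x,\lambda)$ be good for a $\delta$-arc $\zeta$, with time $n$, and let $|x'-x|\le\rho$. Then $s\mapsto F^n\zeta(x'+\rho s)$ is a $\delta$-arc, and $F^j\zeta(x'+\rho s)\in\mathcal R$ for $0\le j<n$ and $|s|\le1$.*

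*Proof.* For $j\le n$, the points $T^j\zeta(x'+\rho s)$ lie at distance at least $\eta=C^{-1}e^{-2L}\delta$ from the ends of $T^j\zeta([x-3\rho,x+3\rho])$. Let $\mathcal R$ be a compact neighborhood in $M_{\rm reg}$ of the set that Lemma 3.1 gives for this $\eta$. Since $n\le N$, the map $F^n$ is uniformly $C^2$-close to $T^n$ near these points when $\nu$ is small.

For $F=T$ the new arc satisfies all the requirements with a uniform margin. Its speed is at least $2\delta$, and its curvature is at most $B/2$ by (F2). Its tangent lies in the interior of $\mathcal C^u$, and it stays $\eta/C$ away from the boundary of its strip.

For the Hölder condition, the factor $|\zeta'|$ contributes at most $|s-s'|^{1/3}$, because $\rho\le C_H^{-3}$. By (F3), the speed of the new arc then varies by a factor at most $\exp(C_dL_0^{1/3}+2)$, so it is at most $L_0$ times this factor. A second use of (F3) gives the Hölder constant $C_H-1$.

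Replacing $T$ by $F$ adds to the logarithm of the speed a $C^1$-small function of the point of $\zeta$ and its unit tangent. Since $\zeta$ has bounded curvature, this function has a small Lipschitz constant in $s$. All the requirements therefore persist. ∎

**Lemma 3.4.** *Let $\delta>0$. There are a compact set $\mathcal R\subset M_{\rm reg}$ and $\nu>0$ with the following property. If $F$ is $\nu$-close to $T$ in $C^2(\mathcal R)$, then every $\delta$-arc contains a point whose forward $F$-orbit stays in $\mathcal R$ and converges to the continuation of $P$.*

*Proof.* Let $V$ be a piece of the local stable manifold of $P$ such that $\iota V$ is an unstable curve. By (F4), choose $\eta$ so that $m_\Gamma\{d_n<2\eta\}\le1/5$ for all large $n$. This holds uniformly when $\Gamma$ is a $\delta$-arc or $\iota V$.

Call a point of $T^{-k}V$ *deep* if its homogeneous component extends at least $2\eta$ on both sides of it. Let $Z$ be the compact set of limits of deep points as $k\to\infty$. Applying (F5) to $\iota V$, with test functions equal to $1$ near $Z$, gives $\mu(Z)\ge4/5$.

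Cover $Z$ by finitely many open balls of radius $c\eta$ centered at deep points $z_i$, and let $O$ be their union. Let $V_i$ be the piece of length $2\eta$, centered at $z_i$, of the corresponding component. The forward orbits of the $V_i$ lie in a compact subset of $M_{\rm reg}$ and converge to $P$. The cones are uniformly transverse. So, for small $c$, a curve tangent to $\mathcal C^u$, of length $2\eta$ and centered at a point of $O$, crosses some $V_i$ in the middle halves of both curves.

By (F4) and (F5), there are $n$ and $\eta'>0$ such that, on every $\delta$-arc, the three conditions
$$T^nx\in O,\qquad d_n(x)\ge2\eta,\qquad \min_{j\le n}d_j(x)\ge\eta'$$
hold with probabilities at least $3/5$, $4/5$ and $9/10$. Hence some $x$ satisfies all three.

The piece of length $2\eta$ centered at $T^nx$ crosses some $V_i$. By (2.1) and (F3), the expansion of the first $n$ iterates on the component of $x$ is uniformly bounded. By Lemma 3.1, the orbit segments leading to this piece therefore lie in a fixed compact subset of $M_{\rm reg}$. The crossing is uniformly transverse and occurs after a bounded time. It thus persists when $T$ is replaced by $F$, and the $V_i$ by their continuations. ∎

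### 3.3. The covering

Choose $\rho_0$, and then $\delta$, so small that Lemma 3.2 applies and the maps $s\mapsto\Psi_0^\pm(\rho_0s,0)$ are $\delta$-arcs with a margin in each condition. Fix $L$ and $N$. Fix $\mathcal R$ and $\nu\le\min(e^{-2L},\rho_0)$ that work in Lemma 3.3, and in Lemma 3.4 for both $P$ and $\iota P$. Let $\mathcal R'\subset M_{\rm reg}$ be a compact neighborhood of $\mathcal R$. All these choices depend on the billiard alone.

We now define the return maps of the soft billiard. Take $Q_0>0$ so small that the flights from $\mathcal R'$ meet $\{Q\le Q_0\}$ only in their initial and final portions, transversally to the level curves of $Q$. Require also that the flights defining $\Psi^\pm_0$ meet this set only in their final portions, again transversally.

On the outgoing section $\{Q=Q_0\}$, use a coordinate $x$ along the curve and its conjugate momentum $p_x$. Identify a point of $M$ with the coordinates $(x,p_x)$ of its outgoing ray. The first return of the soft billiard to this section is then a map $F_\varepsilon:\mathcal R'\to M$ preserving $\cos\varphi\,dr\wedge d\varphi$. In the same way the flow defines maps $\Psi_\varepsilon^\pm:\Sigma^\pm\to M$.

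Call a family $G_\varepsilon$ *tame, with limit $G_0$*, if for every $k$
$$\|G_\varepsilon-G_0\|_{C^k}+\|DG_\varepsilon\|_{C^k}=O(\varepsilon^{a'}),\qquad\|\varepsilon^2\partial^2_\varepsilon G_\varepsilon\|_{C^k}=O(\varepsilon^a).$$
Here $D=\varepsilon\partial_\varepsilon$. Since $2a'\ge a$, compositions of tame families are tame.

**Lemma 3.5.** *The families $F_\varepsilon$ and $\Psi_\varepsilon^\pm$ are tame, with limits $T$ and $\Psi_0^\pm$.*

The convergence is known [TR, RRT]. The bounds on the parameter derivatives are proved in Appendix A.2.

Let $K^+_\varepsilon$ be the set of $\theta\in[-2\rho_0,2\rho_0]$ such that the forward $F_\varepsilon$-orbit of $\Psi^+_\varepsilon(\theta,0)$ stays in $\mathcal R$ and converges to $P_\varepsilon$. Define $K^-_\varepsilon$ in the same way, using $\Psi_\varepsilon^-$ and the time reversal of $P_\varepsilon$. Thus $K^+_\varepsilon$ parametrizes points of $W^s(P_\varepsilon)$ in $\Sigma^+$, and $K_\varepsilon^-$ parametrizes points of $W^u(P_\varepsilon)$ in $\Sigma^-$.

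**Proposition 3.6** (Covering). *After decreasing $\nu$, the following holds for all small $\varepsilon$. Let $\psi:\mathbb R\to\mathbb R$ be such that $\psi-\mathrm{id}$ is bounded by $\nu$ and is $\nu$-Lipschitz. Then $K^\pm_\varepsilon$ are nonempty and*
$$\inf\{|\psi(\theta^-)-\theta^+|:\theta^\pm\in K_\varepsilon^\pm\}=0 .$$

*Proof.* We construct centers $c_k^-$ and $c_k^+=\psi(c_k^-)$, radii $\rho_k\to0$, and times $n^\pm_k$ such that both maps
$$\zeta_k^\pm(s)=F_\varepsilon^{\,n_k^\pm}\,\Psi_\varepsilon^\pm(c_k^\pm+\rho_ks,0)$$
are $\delta$-arcs, and all earlier iterates of these points lie in $\mathcal R$. For $k=0$ take $c_0^-=0$ and $n_0^\pm=0$.

Suppose generation $k$ has been constructed. By Lemma 3.2, some pair $(x,\lambda)$ is good for both $\zeta_k^-$ and $\zeta_k^+$. Put
$$c_{k+1}^-=c_k^-+\rho_kx,\qquad\rho_{k+1}=e^{-\lambda}\rho_k .$$
Then $c^+_{k+1}=c_k^++\rho_kx'$ with $|x'-x|\le\nu\le e^{-\lambda}$. Lemma 3.3, applied to each arc, gives generation $k+1$.

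By Lemma 3.4 there are $\theta^\pm\in K^\pm_\varepsilon$ within $\rho_k$ of $c_k^\pm$. They satisfy $|\psi(\theta^-)-\theta^+|\le3\rho_k$. ∎

### 3.4. Parameter dependence of the invariant curves

**Lemma 3.7.** *There are $\beta_0,C,\varepsilon_0>0$ with the following property. Let $\varepsilon_1<\varepsilon_0$ and $\theta^\pm\in K^\pm_{\varepsilon_1}$. Then there are smooth functions $g^\pm(\beta,\varepsilon)$, defined for $|\beta|\le\beta_0$ and $0<\varepsilon<\varepsilon_0$, with $g^\pm(0,\varepsilon_1)=\theta^\pm$. The graph $\theta=g^+(\beta,\varepsilon)$ lies in $W^s(P_\varepsilon)\cap\Sigma^+$, and the graph of $g^-$ lies in $W^u(P_\varepsilon)\cap\Sigma^-$. Moreover, with norms taken in $\beta$:*

*(a) $\|g^\pm\|_{C^4}\le C$ and $C^{-1}\le\mp\partial_\beta g^\pm\le C$;*

*(b) $\|Dg^\pm\|_{C^3}\le C\varepsilon^{a'}$ and $\|\varepsilon^2\partial_\varepsilon^2g^\pm\|_{C^3}\le C\varepsilon^a$;*

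*(c) two such functions $g,\tilde g$ of the same sign satisfy $|\partial_\beta g-\partial_\beta\tilde g|\le C|g-\tilde g|$.*

*Proof.* By strict cone invariance and (F1), the orbits in $\mathcal R'$ are uniformly hyperbolic for all maps $C^1$-close to $T$. Place boxes of a fixed small size along the $F_{\varepsilon_1}$-orbit of $\Psi_{\varepsilon_1}^\pm(\theta^\pm,0)$. For every $\varepsilon<\varepsilon_0$, the graph transform for $F_\varepsilon$ in these boxes gives a stable curve of uniform size, with uniformly bounded derivatives [HP]. The boxes eventually follow the periodic orbit, so this curve lies in the stable manifold of its continuation.

The graph transform is a uniform contraction. Differentiating its fixed point equation bounds the first $\varepsilon$-derivative of the curve by $C\|\partial_\varepsilon F_\varepsilon\|_{C^k}$. It bounds the second by $C(\|\partial^2_\varepsilon F_\varepsilon\|_{C^k}+\|\partial_\varepsilon F_\varepsilon\|_{C^k}^2)$, for a fixed $k$. Pulling back by $\Psi_\varepsilon^\pm$ and using Lemma 3.5, we obtain (b) and the first part of (a).

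A vector of $\mathcal C^s$ corresponds to an incoming pencil that focuses beyond the collision point, at a bounded distance from it. For a pencil focused at $q_1=q_1^f$, formula (3.1) reads $d\beta=\partial_{q_2}Q\,(q_1^*-q_1^f)\,d\theta$. This gives the signs and the bounds on the slopes in (a).

Item (c) is the usual Lipschitz regularity of the stable direction, and we include the argument. Let $e(z)$ be the stable direction at a point whose forward orbit stays in $\mathcal R'$. Let $\mathsf A$ be the differential of $F^m_\varepsilon$ at $z$. Its determinant is bounded above and below independently of $m$. So $\mathsf A^{-1}$ acts on the directions in $\mathcal C^s$ with Lipschitz constant at most $C\|\mathsf A\|^{-2}$.

Fix $m$ so large that $2C\|\mathsf A\|^{-1}\le\frac12$ at all such points. For nearby $z,z'$ we have $|F_\varepsilon^mz-F_\varepsilon^mz'|\le2\|\mathsf A\|\,|z-z'|$ and
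$$|e(z)-e(z')|\le C\|\mathsf A\|^{-2}|e(F_\varepsilon^mz)-e(F_\varepsilon^mz')|+C'|z-z'| .$$
Hence the finite number $S_\eta=\sup|e(z)-e(z')|/(|z-z'|+\eta)$ satisfies $S_\eta\le\frac12S_\eta+C''$, with $C''$ independent of $\eta>0$. Letting $\eta\to0$ shows that $e$ is Lipschitz. Pulling back gives (c). ∎

## 4. Proof of main results

The Main Theorem follows from two lemmata. In both, $\varepsilon_0$ is sufficiently small.

**Lemma 4.1.** *To each $\varepsilon_1<\varepsilon_0$ and each pair $\theta^\pm\in K^\pm_{\varepsilon_1}$ one can associate a smooth splitting function $\Delta$ on $(0,\varepsilon_0)$ such that:*

*(a) if $\Delta(\varepsilon)=0$ and $\Delta'(\varepsilon)\ne0$, then $P_\varepsilon$ has a quadratic homoclinic tangency that unfolds generically;*

*(b) $\varepsilon^2\Delta''(\varepsilon)\le-c\,h(\varepsilon)$, where $c>0$ is independent of $\varepsilon_1$ and of the pair.*

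**Lemma 4.2.** *For each $\varepsilon_1<\varepsilon_0$, as the pair ranges over $K^-_{\varepsilon_1}\times K^+_{\varepsilon_1}$, the values $\Delta(\varepsilon_1)$ form a set whose closure contains $[-\nu/2,\nu/2]$.*

*Proof of the Main Theorem.* (a) Let $[\varepsilon_1-\eta,\varepsilon_1+\eta]\subset(0,\varepsilon_0)$. By Lemma 4.1 there is $c_1>0$ such that every splitting function satisfies $\Delta''\le-2c_1$ on this interval. By Lemma 4.2 we can choose a pair with $0<\Delta(\varepsilon_1)<c_1\eta^2$. Then
$$\Delta(\varepsilon_1-\eta)+\Delta(\varepsilon_1+\eta)\le2\Delta(\varepsilon_1)-2c_1\eta^2<0,$$
so $\Delta$ has a zero in the interval. A concave function that is positive somewhere has nonzero derivative at each of its zeros. Lemma 4.1(a) now gives the tangency.

(b) Apply Theorem 2.3 to the return map on a small section through $P_\varepsilon$, together with the transition along the homoclinic orbit. Let $\mathcal O_j$ be the set of parameters with a generic elliptic orbit of period greater than $j$ that passes within $1/j$ of $P_\varepsilon$. This set is open, and by (a) it is dense. A thin island is an invariant set of positive but not full measure, so the flow is non-ergodic for $\varepsilon\in\mathcal O_1$. The required residual set is $\bigcap_j\mathcal O_j$.

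(c) We first find a regular periodic billiard orbit with nonzero homology class. Take a regular orbit of period two, and a connected double cover of $\mathbb T^2$. The lifted table is dispersing, and the orbit has two lifts. Apply Lemma 3.4 in the cover, with $F=T$, to a piece of the unstable manifold of one lift. This gives a regular orbit from that lift to the other, and the connection is transverse because of the cones.

The projection of this orbit is a transverse homoclinic orbit. By the Birkhoff–Smale theorem, there are regular periodic orbits that follow it exactly once. They do not close up in the cover, so their classes are nonzero.

Apply (a) to one of these orbits, of class $v\ne0$, decreasing $\varepsilon_0$ if necessary. The elliptic orbits of Theorem 2.3 have classes $kv+v_0$, with $v_0$ independent of $k$, and these are nonzero for large $k$. So ballistic islands occur for an open and dense set of parameters. Every trajectory in such an island is displaced by the same nonzero lattice vector at each turn, and the turns take bounded time. Thus $|q(t)-q(0)|\ge ct-C$ on a set of positive measure. ∎

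### 4.1. Proof of Lemmata 4.1 and 4.2

**Stage 1.** We compute the passage from $\Sigma^-$ to $\Sigma^+$ in the critical layer. For $y\in I_\gamma$ put
$$\Theta(y)=-\int_{\mathbb R}w_0'(y+v^2)\,dv .$$
This is a positive multiple of $(1+\gamma y)^{-1/\gamma-1/2}$, or of $e^{-y}$ if $\gamma=0$. In particular $\Theta>0$, $\Theta''>0$, and $\Theta'$ maps $I_\gamma$ onto $(-\infty,0)$.

**Proposition 4.3.** *Let $Y\subset I_\gamma$ be a compact interval. For small $\varepsilon$ and $y\in Y$, the trajectory that enters through $\Sigma^-$ at $(\theta,\beta_*+hy)$ leaves through $\Sigma^+$ at*
$$\big(\theta+h\xi_1,\ \beta_*+h(y+\xi_2)\big).$$
*There is a smooth function $A(\theta)>0$ such that $\xi_1\to A(\theta)\Theta(y)$ and $\xi_2\to0$ as $\varepsilon\to0$, together with all derivatives in $(\theta,y,\log\varepsilon)$.*

*Proof.* Write the trajectory as a graph over $q_1$, and describe it by its tangent line. Equating its curvature to the normal force divided by the squared speed gives
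$$\frac{d\theta}{dq_1}=f\cdot(1+\theta^2)(\partial_{q_2}Q-\theta\,\partial_{q_1}Q),\qquad f=\frac{-W'(Q/\varepsilon)}{\varepsilon\,(1-2W(Q/\varepsilon))}.$$
The intercept satisfies $db=-q_1\,d\theta$. So (3.1) shows that $d\beta$ is a smooth multiple of $(q_1^*-q_1)\,d\theta$, and hence of $u\,d\theta$. While $f$ is small we may use $u$ as the independent variable. We obtain
$$\frac{d\theta}{du}=fA_1(u,\theta,\beta,f),\qquad\frac{d\beta}{du}=ufA_2(u,\theta,\beta,f),$$
where $A_1>0$ and $A_2$ are smooth and do not depend on $\varepsilon$.

Let $\xi_1(u)$ and $\xi_2(u)$ be the increments of $\theta$ and $\beta$, divided by $h$. Since $Q=\beta+u^2$, we have $Q/\varepsilon=t_*+\ell(t_*)z$ with $z=y+\xi_2+u^2/h$. The identity $W(t_*)=h^{3/2}$ then gives $f=h^{1/2}G$, where
$$G=\frac{-w_\varepsilon'(z)}{1-2h^{3/2}w_\varepsilon(z)}.$$
The equations become
$$\frac{d\xi_1}{du}=h^{-1/2}GA_1,\qquad\frac{d\xi_2}{du}=h^{-1/2}u\,GA_2,\qquad|u|\le u_0 .$$

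Suppose that $\xi_2$ and $h\xi_1$ are small. By Lemma 2.4, the first right-hand side, and each of its derivatives in $(\xi_1,\xi_2,\theta,y,\log\varepsilon)$ at fixed $u$, is bounded by
$$Ch^{-1/2}(1+u^2/h)^{-1-a}.$$
The same holds for the second, with an additional factor $|u|$. These two bounds have integrals $O(1)$ and $O(h^{1/2})$.

The solution therefore exists on the whole interval, with $\xi_1=O(1)$ and $\xi_2=O(h^{1/2})$. By Gronwall's inequality, all derivatives of its final value in $(\theta,y,\log\varepsilon)$ are bounded. Substituting $u=h^{1/2}v$ and using dominated convergence, we get $\xi_1\to A(\theta)\Theta(y)$ with $A(\theta)=A_1(0,\theta,0,0)$. Uniform convergence and bounds on all derivatives imply convergence of all derivatives. ∎

**Stage 2.** We define $\Delta$. Let $g^\pm$ be given by Lemma 3.7. Follow the point of the graph of $g^-$ with $\beta=\beta_*+hy$ to its exit point $(\theta_{\rm out},\beta_{\rm out})$, and put
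$$S(y,\varepsilon)=\theta_{\rm out}-g^+(\beta_{\rm out},\varepsilon).$$
By Proposition 4.3, $S=\Delta_0(\varepsilon)+h\,\Phi(y,\varepsilon)$, where
$$\Delta_0(\varepsilon)=g^-(\beta_*,\varepsilon)-g^+(\beta_*,\varepsilon),$$
$$\Phi=\xi_1+y\int_0^1\partial_\beta g^-(\beta_*+shy,\varepsilon)\,ds-(y+\xi_2)\int_0^1\partial_\beta g^+\big(\beta_*+sh(y+\xi_2),\varepsilon\big)\,ds .$$

Put $\kappa=\partial_\beta g^-(0,\varepsilon)-\partial_\beta g^+(0,\varepsilon)$ and $A=A(g^-(0,\varepsilon))$. By Lemma 3.7, these numbers stay in a compact subset of $(0,\infty)$, and their first two $D$-derivatives are $o(1)$. Together with Lemma 2.4(b) and Proposition 4.3, this gives
$$\Phi=\kappa y+A\Theta(y)+o(1)\quad\text{in }C^2\text{ with respect to }(y,\log\varepsilon).$$

The function $\kappa y+A\Theta(y)$ has a unique, nondegenerate minimum at some $y_0\in I_\gamma$. Choose $Y$ so that all possible values of $y_0$ lie in its interior. For small $\varepsilon$, the function $\Phi(\cdot,\varepsilon)$ is then strictly convex on $Y$ and has an interior minimum. Its minimal value $\Phi_{\min}$ is smooth in $\varepsilon$ and satisfies
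$$\Phi_{\min}=\kappa y_0+A\Theta(y_0)+o(1),\qquad D\Phi_{\min}=o(1),\qquad D^2\Phi_{\min}=o(1). \tag{4.1}$$
The last estimate follows from $D^2\Phi_{\min}=D^2\Phi-(D\partial_y\Phi)^2/\partial_y^2\Phi$, evaluated at the minimum. Define
$$\Delta=\min_{y\in Y}S=\Delta_0+h\,\Phi_{\min}.$$

Since $\partial_y\beta_{\rm out}=h(1+o(1))$, the image of the unstable curve is a graph over $\beta$. The function $S$ is its signed distance from the stable curve. Hence a zero of $\Delta$ is a quadratic homoclinic tangency, and $\Delta'$ is the speed of its splitting. This proves Lemma 4.1(a).

**Stage 3.** We prove concavity, using $\varepsilon^2\partial_\varepsilon^2=D^2-D$. Lemma 2.4(b) gives
$$(D^2-D)\beta_*=\big(-\tfrac32\chi^2+o(1)\big)h .$$
By the chain rule and Lemma 3.7,
$$(D^2-D)\Delta_0=(\kappa+o(1))\,(D^2-D)\beta_*+O\big(\varepsilon^a+\varepsilon^{a'}|D\beta_*|+|D\beta_*|^2\big).$$
The error is $o(h)$, because $h=\varepsilon^{\chi+o(1)}$, $a>\chi$, $a'\ge\chi$ and $|D\beta_*|\le\varepsilon^{\chi-o(1)}$.

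Next, by (4.1) and the identity $\chi-1=-\frac32\gamma\chi$,
$$(D^2-D)(h\Phi_{\min})=\big(\chi(\chi-1)\Phi_{\min}+o(1)\big)h=\big(-\tfrac32\gamma\chi^2\,\Phi_{\min}+o(1)\big)h .$$
Adding the two contributions, we find
$$\varepsilon^2\Delta''=-\tfrac32\chi^2\,\big(\kappa(1+\gamma y_0)+\gamma A\Theta(y_0)+o(1)\big)\,h .$$
Since $y_0$ stays in a compact subset of $I_\gamma$, the bracket is bounded below by a positive constant. This proves Lemma 4.1(b).

**Stage 4.** We prove Lemma 4.2. Fix $\varepsilon=\varepsilon_1$, and on $K^-_\varepsilon\times K^+_\varepsilon$ write
$$\Delta=\theta^--\theta^++m(\theta^-,\theta^+).$$
Stage 2 gives $m=o(1)$. We claim that the Lipschitz constant of $m$ is also $o(1)$.

Replace $\theta^-$ by $\tilde\theta^-\in K_\varepsilon^-$, with associated function $\tilde g^-$. Lemma 3.7(c) and Gronwall's inequality give
$$g^-(\beta)-\tilde g^-(\beta)=(\theta^--\tilde\theta^-)(1+O(\beta)).$$
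By Proposition 4.3, the derivative of the exit point with respect to the entering $\theta$ is $(1+O(h),O(h))$. Therefore $S-\tilde S=(\theta^--\tilde\theta^-)(1+o(1))$, uniformly on $Y$. The same estimate then holds for the difference of the minima. Changing $\theta^+$ is treated in the same way, with the opposite sign. This proves the claim.

Extend $m$ to $\mathbb R^2$ with the same supremum and the same Lipschitz constant. Given $|\sigma|\le\nu/2$, the contraction principle defines a function $\psi$ by
$$\theta-\psi(\theta)+m(\theta,\psi(\theta))=\sigma .$$
For small $\varepsilon$, the function $\psi-\mathrm{id}$ is bounded by $\nu$ and is $\nu$-Lipschitz. Every pair satisfies $|\Delta-\sigma|\le2|\psi(\theta^-)-\theta^+|$. By Proposition 3.6, the right-hand side can be made arbitrarily small. ∎

**Remark 4.4.** The Main Theorem remains true if we add to the potential a term whose derivatives in $(q,\varepsilon)$, of all orders, are $O(\varepsilon^k)$ for every $k$. Such a term only adds errors of the same kind to the differential equations in Proposition 4.3 and Appendix A.2. This covers the lattice sum of Fermi potentials studied in [K], when the limiting discs are disjoint.

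## Appendix A. Technical appendix

### A.1. Proof of Lemma 2.4

If $t_\infty=\infty$, then $\ell(t)/t\to\gamma$. If $t_\infty<\infty$, then $W(t_\infty)=0$ forces $\ell\to0$; hence $\gamma=0$ and $\ell(t)=o(t_\infty-t)$. In both cases $\int^{t_\infty}dt/\ell=\infty$.

By induction, $W^{(j)}$ is $W\ell^{-j}$ times a polynomial in the bounded functions $\ell^{\,i-1}\ell^{(i)}$. So $|W^{(j)}|\le C_jW\ell^{-j}$ near $t_\infty$. Also
$$\big(\log(W\ell^{-j})\big)'=-\frac{1+j\ell'}{\ell}. \tag{A.1}$$
Let $\eta>0$, let $s$ be close to $t_\infty$, and let $t=s+\ell(s)z<t_\infty$ with $z\ge0$. Then $\ell(t)\le\ell(s)(1+(\gamma+\eta)z)$. Integrating (A.1), we obtain
$$(W\ell^{-j})(t)\le(W\ell^{-j})(s)\,\big(1+(\gamma+\eta)z\big)^{-\frac{1+j\gamma-j\eta}{\gamma+\eta}}\le C\,(W\ell^{-j})(s)\,(1+z)^{-j-a}. \tag{A.2}$$
The last inequality holds for small $\eta$, since $a<1/\gamma$. Keeping $s$ fixed gives (a).

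By (A.1) with $j=3/2$, the function $W\ell^{-3/2}$ decreases to zero near $t_\infty$. So $t_*$ is well defined and tends to $t_\infty$. Differentiating its defining equation gives
$$Dt_*=-k_*\ell(t_*),\qquad k_*=\frac{3}{2+3\ell'(t_*)}\to\tfrac32\chi .$$
Hence $D\beta_*-\beta_*=-k_*h$ and $Dh/h=1-k_*\ell'(t_*)\to\chi$.

On functions of $t_*$, the operator $D$ acts as $-k_*\ell\,\partial_t$. By admissibility, all $D$-derivatives of $k_*$ and of $\ell'(t_*)$ are therefore bounded. A convergent function of $\log\varepsilon$ whose derivatives are all bounded has all its derivatives tending to zero. Integrating the formulas for $Dh$ and $Dt_*$ gives $h=\varepsilon^{\chi+o(1)}$ and $|\beta_*|\le\varepsilon^{\chi-o(1)}$. The bounds on $D^j\beta_*$ follow, which proves (b).

Locally uniformly on $I_\gamma$, the point $t_*+\ell(t_*)z$ tends to $t_\infty$ from below, and
$$-\frac{w_\varepsilon(z)}{w'_\varepsilon(z)}=\frac{\ell(t_*+\ell(t_*)z)}{\ell(t_*)}\to1+\gamma z .$$
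This gives the convergence in (c), and the bounds on $\partial_z^kw_\varepsilon$ for bounded $z$. For $z\ge0$ the bounds follow from (A.2) with $s=t_*$. Finally,
$$Dw_\varepsilon=-k_*\big[(1+\ell'(t_*)z)\,\partial_zw_\varepsilon+w_\varepsilon\big],$$
and induction on $j$ gives the bounds on $D^j\partial_z^kw_\varepsilon$. ∎

### A.2. Proof of Lemma 3.5

Near the boundary use coordinates $(x,Q)$, with $x$ constant on the gradient lines of $Q$. Fix a large $t_1>0$, so that $W(t_1)$ is small. We cut each trajectory where $Q=Q_0$ and where $Q=\varepsilon t_1$, and show that each piece defines a tame family.

*The region $Q\ge Q_0$.* By Lemma 2.4(a), the potential and its $D$-derivatives are $O(\varepsilon^a)$ in every $C^k$ norm. So the passage is tame, and its limit is the free flight.

*The region $\varepsilon t_1\le Q\le Q_0$.* The motion is uniformly transverse to the level curves of $Q$. We solve the energy equation for $p_Q$ and use $Q$ as time. The resulting equations for $(x,p_x)$ depend on the potential only through its value $w=W(Q/\varepsilon)$, and they do so smoothly.

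Let $Z$ be the value at $Q=0$ of the solution with $w=0$ through the current point. Then $dZ/dQ=w\,X(Z,Q,w)$ for a smooth $X$. In the variable $t=Q/\varepsilon$ this reads
$$\frac{dZ}{dt}=\varepsilon W(t)\,X\big(Z,\varepsilon t,W(t)\big),\qquad t_1\le t\le Q_0/\varepsilon .$$
In every $C^k$ norm in $Z$, the right-hand side and its first two $\varepsilon$-derivatives are $O(\varepsilon W)$, $O(W)$ and $O(tW)$. Since $W=O(t^{-a})$, with $a<2$ and $a\ne1$, their integrals are $O(\varepsilon^{a'})$, $O(\varepsilon^{a'-1})$ and $O(\varepsilon^{a-2})$.

By Lemma 2.4(a), the moving endpoint $t=Q_0/\varepsilon$ contributes $O(\varepsilon^{a-1})$ to the first $\varepsilon$-derivative of the solution and $O(\varepsilon^{a-2})$ to the second. The quadratic terms in the second variational equation contribute $O(\varepsilon^{2a'-2})=O(\varepsilon^{a-2})$. Gronwall's inequality shows that the passage is tame, and that its limit is the identity in the coordinate $Z$. The change between $Z$ and $(x,p_x)$ at $Q=\varepsilon t_1$ is smooth in $\varepsilon\geq0$, and hence also tame.

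*The region $Q\le\varepsilon t_1$.* Divide time by $\varepsilon$ and use the variables $(x,p_x,t,p_Q)$. The equations of motion are then smooth in $\varepsilon$ up to $\varepsilon=0$. At $\varepsilon=0$ the pair $(x,p_x)$ is constant, and $t$ performs a one-dimensional motion in the potential $W$. Its energy lies in $(W(t_1),1/2]$. It therefore turns at a point where $W'<0$, and returns to $t_1$ with nonzero speed after a bounded time.

This passage is thus smooth in $\varepsilon\ge0$, and in particular tame. At $\varepsilon=0$ it preserves $(x,p_x)$ and reverses $p_Q$, which is the law of elastic reflection. Composing the pieces proves the lemma. ∎
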